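\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}_+^*}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
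\newcommand{\vphi}{\varphi}
\newcommand{\alh}{\widehat{\alpha}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\unif}{\operatorname{unif}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\jb}{\bar{\jmath}}
\newcommand{\ib}{\bar{\imath}}
\newcommand{\se}{\mathsf{e}}

\begin{document}

\begin{center}
{\LARGE\bf Nonsingular Gaussian actions on trees:\vspace{0.5ex}\\ a single orbit equivalence class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
A nonelementary discrete group of automorphisms of a locally finite tree has a one-parameter family of nonsingular Gaussian actions. They are ergodic, nonamenable and of type III$_1$ below a critical parameter, and dissipative above it. We prove that below the critical parameter, all these actions are orbit equivalent: the orbit equivalence relation does not depend on the group, the tree or the parameter. In particular, they are all strongly ergodic, which answers a question of Marrakchi and Vaes, and their crossed products are one and the same full factor. The proof is based on a cut and paste technique for random trees of equivalence classes. We also classify up to orbit equivalence two families of nonsingular Bernoulli actions of free products $\Z * \Lambda$, settling a question raised by Vaes and Verjans.
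\end{abstract}

\section{Introduction}

An affine isometric action $\alpha$ of a countable group $\Gamma$ on a real Hilbert space $H$ induces a family $(\alh^t)_{t>0}$ of nonsingular actions on the Gaussian probability space $\Hh$. These actions were introduced in \cite{AIM19}, and the results of \cite{AIM19,MV20} show in many cases that they are ergodic and of type III$_1$. For amenable actions, this completes the classification up to orbit equivalence, since there is only one amenable ergodic equivalence relation of type III$_1$ \cite{Kri76,CFW81}. For nonamenable actions, the type is merely a first invariant. One would like to know how much of $\Gamma$, $\alpha$ and $t$ is remembered by the orbit equivalence relation, or by the factor $L^\infty(\Hh) \rtimes \Gamma$.

We solve this problem for the basic example of the theory. Let $T$ be a locally finite tree and $\Gamma < \Aut(T)$ a nonelementary discrete subgroup, with Poincar\'e exponent $\delta(\Gamma)$. The metric of $T$ is of negative type and thus defines an affine isometric action $\alpha$ of $\Gamma$. By \cite[Theorem A]{AIM19} and \cite[Theorem 6.1]{MV20},
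\begin{equation}\label{eq.known}
\alh^t \text{ is ergodic, nonamenable and of type III$_1$ when } 0 < t < 2\sqrt{2\delta(\Gamma)} \; ,
\end{equation}
while $\alh^t$ is dissipative when $t > 2\sqrt{2\delta(\Gamma)}$.

There were reasons to expect many orbit equivalence classes in the range \eqref{eq.known}. Consider the free group $\F_n$ acting on its Cayley tree, so that $\delta = \log(2n-1)$. The actions $\alh^t$ in this range are pairwise nonconjugate \cite[Theorem A]{AIM19}. Their Koopman representation is contained in a multiple of the regular representation when $t > 2\sqrt{\delta}$, but not when $t < 2\sqrt{\delta}$ \cite[Remark 5.3 and Theorem 6.1]{MV20}. And at $t=0$, where one obtains a probability measure preserving (pmp) Bernoulli action, the rank $n$ is an orbit equivalence invariant \cite{Gab00}. Our main result is that there is nevertheless only one class.

\begin{letterthm}\label{thm.main}
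For $i=1,2$, let $T_i$ be a locally finite tree, $\Gamma_i < \Aut(T_i)$ a nonelementary discrete subgroup and $\alpha_i$ the associated affine isometric action. Let $0 < t_i < 2\sqrt{2\delta(\Gamma_i)}$. Then the nonsingular Gaussian actions $\alh_1^{t_1}$ and $\alh_2^{t_2}$ are orbit equivalent.
\end{letterthm}

The groups may have torsion and need not be finitely generated. So the theorem compares, for instance, $\F_2$, $\F_3$, $\mathrm{PSL}_2(\Z)$ and nonuniform lattices of regular trees. In the next statement, strong ergodicity was known for small $t$. For $\F_n$ on its Cayley tree, it was proven for $t < 2\sqrt{\delta}$ in \cite[Remark 5.3]{MV20}, where the range $2\sqrt{\delta} \leq t < 2\sqrt{2\delta}$ was left open.

\begin{lettercor}\label{cor.main}
All the actions in Theorem \ref{thm.main} are strongly ergodic. Their crossed products are all isomorphic to the same full factor of type III$_1$, through isomorphisms that preserve the canonical Cartan subalgebras.
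\end{lettercor}

The property of the Gaussian distribution that drives the proof is the regularity of its density. We show that some regularity is needed for the method to apply, by considering the nonsingular Bernoulli actions of \cite[Section 7]{VW17}. Let $\Lambda$ be a countably infinite group, let $\Gamma = \Z * \Lambda$ and denote by $a$ the generator of $\Z$. Given equivalent probability measures $\nu \sim \nu'$ on a standard Borel space $Z$, the group $\Gamma$ acts by left translation on
\begin{equation}\label{eq.bernoulli}
(X,\mu) = \prod_{g \in \Gamma} (Z,\mu_g) \; , \quad \mu_g = \begin{cases} \nu & \text{if $g$ ends with a positive power of $a$,}\\ \nu' & \text{otherwise.}\end{cases}
\end{equation}
Write $\sigma = (\log \rd\nu/\rd\nu')_* \nu$. By \cite[Theorem A]{VV22}, when $\Lambda$ is nonamenable, the crossed product remembers the measure class generated by $\sigma$ under convolution and reflection. In the discussion following \cite[Proposition D]{VV22}, the possibility is raised that, for fixed $\Lambda$, the measure class of $\sigma$ determines the action up to orbit equivalence. It turns out that much more is true for regular $\sigma$, and that the statement is false in general. Recall that a subset of $\R$ is \emph{independent} if it is linearly independent over $\Q$.

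\begin{letterthm}\label{thm.bernoulli}
For $i=1,2$, consider the action \eqref{eq.bernoulli} given by a nonamenable biexact group $\Lambda_i$ and measures $\nu_i \sim \nu_i'$ such that $\rd\nu_i/\rd\nu_i'$ is not essentially one-to-one. Denote by $\beta_i$ the pmp Bernoulli action $\Lambda_i \actson [0,1]^{\Lambda_i}$.
\begin{enumerate}
\item If $\sigma_1,\sigma_2$ have lower semicontinuous densities, then the two actions are orbit equivalent if and only if $\beta_1$ and $\beta_2$ are stably orbit equivalent.
\item If $\sigma_1,\sigma_2$ are nonatomic and concentrated on the same independent Borel set, then the two actions are orbit equivalent if and only if $\beta_1$ and $\beta_2$ are orbit equivalent and $\sigma_1 = \sigma_2$.
\end{enumerate}
\end{letterthm}

The ``only if'' parts start from a rigidity theorem of \cite{VV22}. Taking for $\nu,\nu'$ two translates of the standard Gaussian measure on $\R^2$, point~1 is a statement about nonsingular Gaussian actions. It shows that nonamenable vertex stabilizers do leave a trace in the orbit equivalence relation.

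To prove these results, we describe an orbit as a random tree of \emph{blocks} that are joined by \emph{links}. Each block is a class of an auxiliary equivalence relation $\cS$. Suppose first that $\cS$ is ergodic of type III$_1$. We then decompose the law of a link into countably many product pieces, and slide the two ends of each piece to a standard position. Since $\cS$ can rescale the measure, both the number and the law of the links are forgotten in the process (Section \ref{sec.III1}). For the actions in Theorem \ref{thm.main}, the blocks are finite. We use nonamenability and a percolation argument to group them into blocks of type III$_1$, leaving some links unused. It follows that new links can be added without changing the equivalence relation. Two models are then compared by adding to each of them the links of the other (Section \ref{sec.absorption}).

The closest earlier results are Bowen's theorems that the pmp Bernoulli actions of $\F_n$ are all orbit equivalent, and stably orbit equivalent for different finite $n \geq 2$ \cite{Bow11a,Bow11b}; see also \cite{MRV13}. We borrow from there the idea of moving edges in a way that preserves independence. It is also known that a treeable relation of type III is generated by free actions of free groups of every rank, see \cite[Theorem 3.17]{JKL02} and the refinement in \cite{Pou24}; see also \cite{GPTTW26} for related work on Baumslag--Solitar groups. The results of \cite{JKL02,Pou24} produce some new action generating a given relation, whereas we have to identify two given actions. Finally, our decomposition of a link is in the spirit of Nummelin's splitting of Markov kernels \cite{Num78}, and the comparison by mutual absorption is modeled on the use of free absorption in \cite{Shl97}.

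\section{Notations and preliminaries}

Measure spaces are standard and $\sigma$-finite, and may have atoms. Equivalence relations are nonsingular and have countable classes. Null sets are discarded without mention.

\subsection{Nonsingular equivalence relations}

Let $\cS$ be an equivalence relation on $(Y,\eta)$. We write $[y]$ for the class of $y$, and $[[\cS]]$ for the set of measurable bijections between subsets of $Y$ whose graph lies in $\cS$. The Radon--Nikodym cocycle $\om$ is normalized by $\eta(\phi(A)) = \int_A \om(\phi(y),y) \, \rd\eta(y)$, and $y \mapsto \om(\phi(y),y)$ is called the \emph{derivative} of $\phi \in [[\cS]]$. A set $W \subset [y]$ is \emph{heavy} if $\sum_{z \in W} \om(z,y) = +\infty$.

The \emph{Maharam extension} is the relation on $Y \times \R$ given by $(y,s) \sim (z,s+\log \om(z,y))$ for $z \in [y]$. It is ergodic if and only if $\cS$ is ergodic of type III$_1$. We say that $\cS$ is of \emph{type I} if it has a measurable transversal. The \emph{conservative part} of $\cS$ is the complement of the largest invariant set on which $\cS$ is of type I. We use the following classical facts, see \cite{Sch77,CFW81}.
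\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $\eta$ is finite, the conservative part is the union of the heavy classes.
\item\label{F2} The Maharam extension of a conservative relation is conservative.
\item\label{F3} If $\cS$ is ergodic of type III, any two nonnull sets are mapped onto each other by an element of $[[\cS]]$. In particular, $\cS$ is isomorphic to its restriction to any nonnull set.
\item\label{F4} Relations of type I and increasing unions of amenable relations are amenable. If $\psi : Y \to Y$ is measurable and $\cS = \{(y,z) \mid \exists n,k : \psi^n(y) = \psi^k(z)\}$, then $\cS$ is amenable.
\end{enumerate}

\subsection{Bernoulli extensions}

Let $(K_y)_{y \in Y}$ be a measurable field of standard probability spaces. Denote by $(Y_1,\eta_1)$ the space fibered over $(Y,\eta)$ whose fiber at $y$ is the product probability space $\prod_{z \in [y]} K_z$. Moving $y$ in its class, while keeping the element of the product fixed, defines an equivalence relation $\cS_1$ on $Y_1$. We call it a \emph{Bernoulli extension} of $\cS$, and we call it \emph{nontrivial} if $K_y$ is not a single atom for a nonnull set of $y$. Its Radon--Nikodym cocycle is that of $\cS$. Subrelations and partial isomorphisms of $\cS$ lift canonically to $\cS_1$. When $K_y = [0,1]$ for all $y$, we write $\cS_1 = B(\cS)$.

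\begin{remark}\label{rem.decoration}
Let $\Gamma \actson X$ be a free nonsingular action and let $W$ be a countable $\Gamma$-set with finite stabilizers. Given $x \in X$, decorate the points $w \in W$ with independent random variables, whose laws $K_{x,w}$ depend equivariantly on $(x,w)$. The resulting action generates a Bernoulli extension of the orbit relation of $\Gamma \actson X$. Indeed, $\Gamma \actson X \times W$ has a fundamental domain $\Omega$, and we can put $K_x = \prod_{w : (x,w) \in \Omega} K_{x,w}$.
\end{remark}

The first point of the next lemma is a variant of \cite[Theorem 2.3]{SW82}.

\begin{lemma}\label{lem.bernoulli}
Let $\cS_1$ be a Bernoulli extension of $\cS$.
\begin{enumerate}
\item If $\cT \subset \cS$ is conservative, every function on $Y_1$ that is invariant under the lift of $\cT$ factors through $Y$. Every function on $Y_1 \times \R$ that is invariant under the Maharam extension of this lift factors through $Y \times \R$.
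\item If $\cS$ is ergodic of type III and $\cS_1$ is nontrivial, then $\cS_1 \cong B(\cS)$.
\item If $\cS$ is ergodic of type III and is itself a nontrivial Bernoulli extension of some relation, then $\cS_1 \cong \cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.\ Let $F$ be bounded and invariant. Its restriction $F_y \in L^2(\prod_{z \in [y]} K_z)$ only depends on the $\cT$-class of $y$. Write $F_y = \sum_W F_{y,W}$, where $W$ runs through the finite subsets of $[y]$ and $F_{y,W} \in \bigotimes_{z \in W} (L^2(K_z) \ominus \mathbb{C}1)$. If $F_y$ is not constant, only finitely many nonempty $W$ maximize $\|F_{y,W}\|_2$. Let $\psi(y)$ be the least element of their union, for a fixed Borel linear order on $Y$. The map $\psi$ is $\cT$-invariant and countable-to-one. If its domain were nonnull, it would be injective on a nonnull set. That set meets every $\cT$-class at most once, contradicting conservativity. The second statement follows from the first and \ref{F2}, because the Maharam extension of $\cS_1$ is a Bernoulli extension of the Maharam extension of $\cS$.

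2.\ Take $\eps > 0$ and a nonnull set $A$ such that for $y \in A$, all atoms of $K_y$ have mass at most $1-\eps$. Partition $A$ into infinitely many nonnull sets. By \ref{F3}, there is a map $\psi : Y \to Y$ with graph in $\cS$ that sends each of them onto $Y$. The spaces $\prod_{z \in \psi^{-1}(y)} K_z$ are nonatomic, so we can measurably identify them with $[0,1]$.

3.\ Let $\cS$ be a nontrivial Bernoulli extension of $\cQ$. Then $\cQ$ is ergodic of type III, since invariant sets and invariant measures lift. We may assume that $\cS_1$ is nontrivial. As $B(B(\cQ))$ is a Bernoulli extension of $\cQ$, point 2 gives $\cS_1 \cong B(\cS) \cong B(B(\cQ)) \cong B(\cQ) \cong \cS$.
\end{proof}

\subsection{Amenable subrelations of type III$_1$}

The following lemma is presumably folklore.

\begin{lemma}\label{lem.affine}
Let $\cS$ be ergodic of type III$_1$ on $(Y,\eta)$. There is a nonsingular identification of $(Y,\eta)$ with $(\R,\Leb)$ under which $\cS$ contains the orbit relation of the affine group $\Q \rtimes \Q_+^*$.
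\end{lemma}

\begin{proof}
The orbit relation of $\Q \rtimes \Q_+^*$ is amenable and ergodic of type III$_1$. By the uniqueness of such a relation \cite{Kri76,CFW81}, it suffices to find a subrelation of $\cS$ with the same properties. We assume that $\eta(Y)=1$.

Let $A \subset Y$ be nonnull, $c = 1/\eta(A)$ and $\delta > 0$. There is a bijection $A \to Y$ in $[[\cS]]$ with derivative in $(ce^{-\delta},ce^{\delta})$. Indeed, by ergodicity of the Maharam extension, any two nonnull sets contain the domain and the range of a nontrivial element of $[[\cS]]$ with derivative in any given open interval. Combining one with derivative in $(ce^{-\delta},c)$ and one with derivative in $(c,ce^\delta)$, in the right proportion, we find one that multiplies the measure of its domain by exactly $c$. A maximal disjoint family of such maps exhausts $A$ and $Y$ simultaneously.

For a finite-to-one map $\psi : Y \to Y$ with graph in $\cS$, put $\widetilde\psi(y,s) = (\psi(y),s+\log\om(\psi(y),y))$. Let $L_0$ be the Banach space of absolutely continuous finite signed measures on $Y \times \R$ with total mass zero. We claim that $\inf_\psi \|\widetilde\psi_*\xi\| = 0$ for every $\xi \in L_0$.

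By density, we may assume that $\xi = \sum_k \eta(Y_k)^{-1} \, \eta|_{Y_k} \otimes \xi_k$, for a finite partition $(Y_k)$ of $Y$ and $\xi_k \in L^1(\R)$. Let $(p_i)$ be the probability vector $(\frac12,\frac13,\frac16)^{\otimes n}$. Partition $Y_k$ into sets of measure $p_i \, \eta(Y_k)$ and let $\psi$ map each of them onto $Y$ as in the previous paragraph. When $\delta \to 0$, the measure $\widetilde\psi_*\xi$ converges in norm to $\eta \otimes (\zeta * \rho^{*n})$, where
$$\zeta = \sum_k \xi_k * \delta_{-\log \eta(Y_k)} \quad\text{and}\quad \rho = \tfrac12 \delta_{\log 2} + \tfrac13 \delta_{\log 3} + \tfrac16 \delta_{\log 6} \; .$$
Since $|\widehat\rho\,| < 1$ on $\R \setminus \{0\}$, we have $\|\zeta * \rho^{*n}\|_1 \to 0$ whenever $\widehat\zeta \in C_c^\infty(\R \setminus \{0\})$. By density, the same holds for all $\zeta \in L^1(\R)$ with integral zero. The claim follows.

Take a sequence $(\xi_n)$ that lists a countable dense subset of $L_0$, repeating every element infinitely often. Choose $\psi_n$ inductively such that $\|(\widetilde\psi_n \circ \cdots \circ \widetilde\psi_1)_* \xi_n\| < 1/n$. The fibers of $\psi_n \circ \cdots \circ \psi_1$ define an increasing sequence of finite subrelations of $\cS$. Their union $\cT$ is amenable. A bounded function $F$ that is invariant under the Maharam extension of $\cT$ satisfies $|\int F \, \rd\xi_n| \leq \|F\|_\infty/n$ for all $n$, and is thus constant.
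\end{proof}

\section{Random trees of equivalence classes}\label{sec.gluing}

In this section, we introduce a gluing construction and five operations that do not change its outcome. Fix an equivalence relation $\cS$ on $(Y,\eta)$. For a measure $m$ on $Y \times Y \times \Rp$, let $\overline{m}$ be the image of $r \, \rd m(y,y',r)$ under $(y,y',r) \mapsto (y',y,1/r)$. The map $m \mapsto \overline{m}$ is an involution.

\begin{definition}
A \emph{gluing datum} over $\cS$ is a family $D = (m_j)_{j \in J}$ of nonzero measures on $Y \times Y \times \Rp$, indexed by a countable set $J$ with a fixed point free involution $j \mapsto \jb$, such that $m_{\jb} = \overline{m_j}$ and such that the first marginal of $m_j$ equals $\eta|_{A_j}$ for some $A_j \subset Y$.
\end{definition}

We call $J$ the set of \emph{types}, and we choose $J^+ \subset J$ containing one element of every pair $\{j,\jb\}$. We disintegrate $m_j = \int_{A_j} \delta_y \otimes \kappa_{j,y} \, \rd\eta(y)$, where $\kappa_{j,y}$ is a probability measure on $A_{\jb} \times \Rp$.

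A \emph{configuration} consists of \emph{blocks} and \emph{links}. Every block is a copy of an $\cS$-class. Its elements are called \emph{sites}, and each site $v$ has a \emph{position} $y(v) \in Y$. A \emph{port} is a pair $(v,j)$ with $y(v) \in A_j$. Every port $(v,j)$ is joined by exactly one link to a port $(v',\jb)$, in such a way that the blocks and links form a tree. The link carries a \emph{label} in $[0,1]$ and a \emph{ratio}, which is $r$ from $v$ to $v'$ and $1/r$ from $v'$ to $v$. One site is distinguished as the \emph{root}.

We define a measure $\mu$ on the space $X$ of configurations, taken up to isomorphism, by the following exploration. The position $y_0$ of the root has distribution $\eta$, and the block of the root is a copy of $[y_0]$. Independently for every port $(v,j)$ that has no link yet, draw $(y',r)$ from $\kappa_{j,y(v)}$ and draw an independent uniform label. Create a new copy of $[y']$, and link $(v,j)$ to its port $(y',\jb)$ with ratio $r$. Then repeat. Using a Borel enumeration of the $\cS$-classes, all draws are indexed by a fixed countable set, so that $(X,\mu)$ is a standard measure space.

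We denote by $\cR(D)$ the equivalence relation on $X$ given by moving the root. Since the labels are distinct and $j \neq \jb$, different sites give nonisomorphic rooted configurations. So we identify a class of $\cR(D)$ with the set of sites of a configuration.

\begin{lemma}\label{lem.RN}
The relation $\cR(D)$ is nonsingular. The subrelation given by moving the root inside its block is a Bernoulli extension of $\cS$. Moving the root along a link with ratio $r$ has derivative $r$.
\end{lemma}

\begin{proof}
The second statement holds by construction: $K_y$ describes the links at the site $y$ and everything beyond them. A configuration whose root has a port of type $j$ consists of the triple $(y,y',r)$, with distribution $m_j$, of a label, and of the two halves that remain when the link is removed. Given $(y,y',r)$, these halves are independent, and their laws are determined by the same rule from $(y,j)$ and from $(y',\jb)$. Moving the root along the link exchanges the halves. So the last statement is the identity $m_{\jb} = \overline{m_j}$. The two kinds of moves generate $\cR(D)$.
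\end{proof}

If $(Y_1,\eta_1)$ is fibered over $(Y,\eta)$, with probability measures $\eta_1^y$ on the fibers, we define the \emph{lift} of $m$ as the measure $\int \eta_1^y \otimes \eta_1^{y'} \otimes \delta_r \, \rd m(y,y',r)$ on $Y_1 \times Y_1 \times \Rp$.

\begin{lemma}\label{lem.moves}
Each of the following operations turns $D$ into a gluing datum $D'$ with $\cR(D') \cong \cR(D)$.
\begin{enumerate}
\item \emph{Change of measure.} Given $f : Y \to \Rp$, replace $\eta$ by $f\eta$, and replace $m_j$ by the image of $f(y) \, m_j$ under $(y,y',r) \mapsto (y,y',r f(y')/f(y))$.
\item \emph{Sliding.} Given $\phi_j \in [[\cS]]$ with domain $A_j$ and constant derivative $d_j$, replace $m_j$ by the image of $d_j \, m_j$ under $(y,y',r) \mapsto (\phi_j(y),\phi_{\jb}(y'), r d_{\jb}/d_j)$.
\item \emph{Grouping.} Given $J_0 \subset J$ that is stable under the involution, replace $\cS$ by $\cR((m_j)_{j \in J_0})$, whose base space is fibered over $Y$ by the position of the root. Let $D'$ consist of the lifts of the $m_j$ with $j \notin J_0$.
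\item \emph{Splitting.} Suppose that $m_j = \sum_{i \in I_j} m_i$ are countable decompositions into nonzero measures, with $I_{\jb} = \{\ib \mid i \in I_j\}$ and $m_{\ib} = \overline{m_i}$. Let $p_i \, \eta$ be the first marginal of $m_i$. Replace $\cS$ by the Bernoulli extension on $(Y_1,\eta_1)$ in which every pair $(y,j)$ with $y \in A_j$ independently receives the index $i \in I_j$ with probability $p_i(y)$. Let $A_i \subset Y_1$ be the set where the pair $(y,j)$ at the base point has index $i$. Let $D'$ consist of the measures
$$m_i' = \frac{1}{p_i(y) \, p_{\ib}(y')} \cdot (\text{lift of } m_i)\big|_{A_i \times A_{\ib} \times \Rp} \; .$$
\item \emph{Lifting.} If $\cS$ is ergodic of type III and $J \neq \emptyset$, replace $\cS$ by any Bernoulli extension, and every $m_j$ by its lift.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions on the marginals and on $\overline{m}$ are immediate from the formulas. In each case, we give an invertible transformation of configurations that keeps the set of sites and does not refer to the root. It then suffices to compare the two explorations, port by port.

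1.\ Multiply the ratio from $v$ to $v'$ by $f(y(v'))/f(y(v))$. The measures then agree, up to the density $f$ at the root.

2.\ Move the end of the link at a port $(y,j)$ to the site $\phi_j(y)$ of the same block, and multiply its ratio by $d_{\jb}/d_j$. In every block, this is a bijection between old and new ports, which respects the port through which the block is entered. The image of $\kappa_{j,y}$ is the new kernel at $\phi_j(y)$.

3.\ Take as new blocks the connected components for the links with type in $J_0$. When such a component is entered at a site with position $y'$, through a link with type outside $J_0$, it is a random configuration for $(m_j)_{j \in J_0}$ rooted at $y'$. This is what the lifted measures prescribe.

4.\ Read every link from the port whose type $j$ belongs to $J^+$, and let $(y,y',r)$ be its data. Cut $[0,1]$ into intervals of length $\frac{\rd m_i}{\rd m_j}(y,y',r)$, $i \in I_j$. If the label lies in the $i$'th interval, give the two ports the indices $i$ and $\ib$, and rescale the label to $[0,1]$. This is invertible. Note that $\frac{\rd m_{\ib}}{\rd m_{\jb}}(y',y,1/r) = \frac{\rd m_i}{\rd m_j}(y,y',r)$. So for every $j \in J$, whether or not it belongs to $J^+$, a port $(y,j)$ that is being explored receives the index $i$ with probability $p_i(y)$. Given this index, $(y',r)$ is drawn from the disintegration of $m_i$ at $y$ and the new label is uniform. In the new block, the entrance port has index $\ib$ and the other ports receive independent indices. This is the exploration for $(m_i')$.

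5.\ A configuration for $D'$ is a configuration for $D$, together with independent variables $k_v \in K_{y(v)}$ at all sites. Fix $j \in J$ and, by \ref{F3}, a bijection $\phi : Y \to A_j$ in $[[\cS]]$. Using a measurable family of isomorphisms $K_y \times [0,1] \cong [0,1]$, merge $k_v$ with the label of the link at the port $(\phi(v),j)$.
\end{proof}

\begin{definition}
A \emph{box} is a nonzero finite measure of the form $c \; \eta|_B \otimes \eta|_{B'} \otimes \Leb|_I$, where $c > 0$, $B,B' \subset Y$ and $I \subset \Rp$ is a compact interval. A measure is \emph{regular} if it is a countable sum of boxes. A gluing datum is regular if all $m_j$ are regular.
\end{definition}

\begin{lemma}\label{lem.regular}
Let $B,B' \subset Y$, let $f : B \to \Rp$ and $f' : B' \to \Rp$ be measurable, and let $\Phi : (\Rp)^3 \to [0,+\infty]$ be lower semicontinuous. The measure with density $\Phi(f(y),f'(y'),r)$ with respect to $\eta|_B \otimes \eta|_{B'} \otimes \Leb$ is regular.

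Consequently, $\overline{m}$ is regular whenever $m$ is. Regularity of a gluing datum is preserved by change of measure, by grouping, and by splitting into regular pieces.
\end{lemma}

\begin{proof}
Partition $(\Rp)^3$ into cubes that are dyadic of side $2^{-n}$ in logarithmic coordinates. Define $\Phi_n$ as $\min\{n,\inf_Q \Phi\}$ on each cube $Q$. Then $\Phi_0 = 0$ and $\Phi_n$ increases pointwise to $\Phi$. So $\Phi = \sum_n (\Phi_{n+1} - \Phi_n)$ is a countable positive combination of indicator functions of cubes. Since $\eta$ is $\sigma$-finite, the first statement follows.

The lift of a box is a box. The involution, a change of measure, and multiplication by a function of $y$ and a function of $y'$, all turn a box into a measure as in the first statement. The second statement follows.
\end{proof}

\section{Gluing blocks of type III$_1$}\label{sec.III1}

We now prove that over a relation of type III$_1$, neither the number of types nor the laws of the links matter.

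\begin{theorem}\label{thm.III1}
Let $\cS$ be ergodic of type III$_1$. If $D_1$ and $D_2$ are nonempty regular gluing data over $\cS$, then $\cR(D_1) \cong \cR(D_2)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem.affine} and a change of measure, we may assume that $(Y,\eta) = (\R,\Leb)$ and that $\cS$ contains the orbits of $\Q \rtimes \Q_+^*$. For $q > 0$ and $0 < \eps < 1$, write
$$I(q,\eps) = [q(1-\eps),q(1+\eps)] \quad\text{and}\quad b_\eps = \Leb|_{[0,1]} \otimes \Leb|_{[0,1]} \otimes \unif(I(1,\eps)) \; .$$
Both $b_\eps$ and $\overline{b_\eps}$ have first marginal $\Leb|_{[0,1]}$. For $0<\eps_0<1$, let $D(\eps_0)$ be the gluing datum that consists of countably infinitely many copies of the pair $b_\eps,\overline{b_\eps}$, for every rational $\eps \in (0,\eps_0)$. Fix a nonempty regular datum $D = (m_j)_{j \in J}$. It suffices to prove that $\cR(D) \cong \cR(D(\eps_0))$ for all small enough $\eps_0$.

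\smallskip
{\bf Step 1: choice of the boxes.} Write every $m_j$, $j \in J^+$, as a countable sum of boxes. Fix one of these boxes $b$. Take a rational $q_0$ and any $\eps_0$ so small that the interval of $b$ contains $I(q_0,\eps_0)$. We call $I(q,\eps)$ \emph{admissible} if $q,\eps$ are rational and $0 < \eps < \eps_0$. Up to a countable set, every interval in $\Rp$ is a countable disjoint union of admissible intervals.

Write $b$ as a sum of positive multiples of itself, indexed by the pairs $(\eps,n)$ with $\eps \in \Q \cap (0,\eps_0)$ and $n \in \N$. Cut the interval of every box into admissible intervals, taking care that $I(q_0,\eps)$ is one of them for the copy $(\eps,n)$ of $b$. Finally, write every resulting box as a countable sum of multiples of itself with rational total mass. We have obtained decompositions $m_j = \sum_{i \in I_j} m_i$, $j \in J^+$, in which $m_i$ is a box with rational mass $a_i$ and admissible interval $I(q_i,\eps_i)$. Every rational $\eps \in (0,\eps_0)$ occurs infinitely often among the $\eps_i$.

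\smallskip
{\bf Step 2: splitting.} Split $D$ along these decompositions. We get a datum $(m_i')$ over a Bernoulli extension $\cS_1$ on $(Y_1,\eta_1)$. Since $m_i$ is a box, the functions $p_i$ and $p_{\ib}$ are constant on their supports. So $m_i'$ is the box on $A_i \times A_{\ib} \times I(q_i,\eps_i)$ with mass $a_i$. The mean value of $r$ on $I(q_i,\eps_i)$ is $q_i$. Computing the total masses of $m_i'$ and $\overline{m_i'}$, we find that
$$\eta_1(A_i) = a_i \in \Q \quad\text{and}\quad \eta_1(A_{\ib}) = q_i a_i \in \Q \; .$$

\smallskip
{\bf Step 3: sliding.} Let $U_s \subset Y_1$ be the inverse image of $[0,s]$. The translation action of $\Q$ on $\R$ is conservative, ergodic and measure preserving. By Lemma \ref{lem.bernoulli}, its lift to $Y_1$ is ergodic. So every subset of $Y_1$ of finite measure $s>0$ is mapped onto $U_s$ by a measure preserving element of $[[\cS_1]]$. When $s$ is rational, the lift of the dilation by $1/s$ belongs to $[[\cS_1]]$ and maps $U_s$ onto $U_1$ with derivative $1/s$.

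We thus find bijections $\phi_i : A_i \to U_1$ and $\phi_{\ib} : A_{\ib} \to U_1$ in $[[\cS_1]]$, with constant derivatives $1/a_i$ and $1/(q_i a_i)$. Sliding along these maps divides the ratios of type $i$ by $q_i$. It turns $m_i'$ into the box of mass $1$ on $U_1 \times U_1 \times I(1,\eps_i)$, which is the lift of $b_{\eps_i}$. The resulting datum is therefore the lift of $D(\eps_0)$ to $\cS_1$. We conclude by point 5 of Lemma \ref{lem.moves}.
\end{proof}

\section{An absorption principle}\label{sec.absorption}

The aim of this section is the following uniqueness theorem, from which Theorem \ref{thm.main} will be deduced.

\begin{theorem}\label{thm.unique}
For $i=1,2$, let $D_i$ be a regular gluing datum over an equivalence relation $\cS_i$ with finite classes. If $\cR(D_1)$ and $\cR(D_2)$ are ergodic and nonamenable, then $\cR(D_1) \cong \cR(D_2)$.
\end{theorem}

When $D$ and $E$ are gluing data over the same relation, we write $D \sqcup E$ for their disjoint union.

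\begin{proposition}\label{prop.absorb}
Let $D$ be a nonempty regular gluing datum over $\cS$ such that $\cR(D)$ is ergodic. Assume that one of the following conditions holds.
\begin{enumerate}[label=(\alph*)]
\item The relation $\cS$ is conservative.
\item The relation $\cS$ has finite classes and $\cR(D)$ is nonamenable.
\end{enumerate}
Then $\cR(D)$ is of type III$_1$, and $\cR(D \sqcup E) \cong \cR(D)$ for every regular gluing datum $E$ over $\cS$.
\end{proposition}

\begin{proof}
By a change of measure, splittings and groupings, we will turn $D$ into a nonempty regular datum $D'$ over an ergodic relation $\cS'$ of type III$_1$. This suffices. Indeed, $\cR(D')$ is then of type III$_1$ by Lemmas \ref{lem.RN} and \ref{lem.bernoulli}. Moreover, we can apply the same operations to $D \sqcup E$, never splitting or grouping a type of $E$. This gives a regular datum $D' \sqcup E'$ over the same relation $\cS'$, and Theorem \ref{thm.III1} says that $\cR(D' \sqcup E') \cong \cR(D')$.

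\smallskip
{\bf Step 1.} We first reduce to the case where the conservative part $C$ of $\cS$ satisfies
\begin{equation}\label{eq.CC}
m_j(C \times C \times \Rp) > 0 \quad\text{for some $j \in J$.}
\end{equation}
This is trivial in case (a). Assume (b), and make $\eta$ a probability measure. Split every $m_j$ as $\sum_{n \geq 1} 2^{-n} m_j$. This equips the links with i.i.d.\ \emph{levels} $n$, independent of the rest of the configuration. An \emph{$N$-cluster} is the set of sites of a connected component that remains when all links of level $>N$ are removed. The $N$-clusters are the classes of subrelations $\cR_N$ that increase to $\cR(D)$. By \ref{F4}, we can fix $N$ such that $\cR_N$ is nonamenable.

The two \emph{sides} of a link are the $N$-clusters of its two ends, after that link has been removed. We claim that with positive probability, there is a link with two heavy sides. The argument is a weighted version of the usual one on ends of treeings, cf.\ \cite{TT25}. Assume that the claim fails. Then every link inside a heavy $N$-cluster has exactly one heavy side, and we orient it towards that side. A block cannot have two outgoing links, because the heavy side of the one would be contained in the nonheavy side of the other. Since the cluster is a tree, it follows that the oriented paths starting at any two of its blocks meet. Let $\psi$ send a site to the far end of the outgoing link of its block or, if there is no such link, to the site of its block with the least position, for a Borel linear order on $Y$. On the heavy clusters, $\cR_N$ is given by $\psi$ as in \ref{F4}. On the other clusters, $\cR_N$ is of type I by \ref{F1}. So $\cR_N$ is amenable. This contradiction proves the claim.

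By nonsingularity, there is a $j$ such that with positive probability, the root has a port of original type $j$ whose link has two heavy sides. This event does not involve the level of that link. So with positive probability, its level is moreover equal to $N+1$. Now group all types of level $\leq N$. The new blocks are the $N$-clusters. By \ref{F1}, the conservative part of the new block relation consists of the heavy ones. So \eqref{eq.CC} holds for the new datum, which is regular. We again denote it by $D$, over $(Y,\eta,\cS)$.

\smallskip
{\bf Step 2.} Since $m_j$ is regular and satisfies \eqref{eq.CC}, we can write $m_j = b + b + m$, where $b$ is a box on $B \times B' \times I$ with $B,B' \subset C$, and where $m$ is regular and nonzero. Split $j$ accordingly into three types $j_1,j_2,j_3$. Then group all types except $j_1$ and $\jb_1$. We obtain a nonempty regular datum $D'$ over a relation $\cS'$. Its blocks are the connected components that remain when the links of type $j_1$ are removed. We prove that $\cS'$ is ergodic of type III$_1$.

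Let $F$ be a bounded invariant function for the Maharam extension of $\cS'$. The subrelation of $\cS'$ given by moving the root inside its $\cS$-block is a Bernoulli extension of $\cS$: the space $K_y$ describes the indices of the ports at $y$ and what is attached to them. We apply Lemma \ref{lem.bernoulli} to $\cS|_C$. It gives a function $F_0$ on $C \times \R$ such that $F(x,s) = F_0(y,s)$ whenever the root of $x$ has position $y \in C$.

The links of type $j_2$ belong to $\cS'$, and their data $(y,y',r)$ have distribution $b$. By Lemma \ref{lem.RN},
$$F_0(y,s) = F_0(y',s+\log r) \quad\text{for a.e.\ } (y,y',r,s) \in B \times B' \times I \times \R \; .$$
So whenever $U,U'$ are intervals with $U' - U \subset \log I$, the function $F_0$ is a.e.\ equal to one and the same constant on $B \times U$ and on $B' \times U'$. By connectedness of $\R$, it is constant on $(B \cup B') \times \R$.

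Because $\cR(D)$ is ergodic, almost every configuration contains a link of type $j_1$. Every component of the complement of these links is then adjacent to one of them, and thus contains a site with position in $B \cup B'$. Therefore, $F$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.unique}]
We may assume that $\cS_i$ lives on a probability space $(Y_i,\eta_i)$. Let $(Y,\eta,\cS)$ be the disjoint union of both. We first realize $\cR(D_1)$ by a datum over $\cS$.

Since $\cR(D_1)$ is nonamenable, $D_1$ has at least one type $j$. Let $P \subset Y_2$ be a transversal for $\cS_2$ and put $q = \eta(P)/\eta(A_j)$. The box
$$b = \eta(P)^{-1} \; \eta|_{A_j} \otimes \eta|_P \otimes \unif([q/2,3q/2])$$
has first marginal $\eta|_{A_j}$, and $\overline{b}$ has first marginal $\eta|_P$. Adding $b$ and $\overline{b}$ to $D_1$, we get a regular datum $E_1$ over $\cS$. In a configuration for $E_1$, every block coming from $Y_2$ has a single port and is thus a leaf of the tree. So the configurations rooted in $Y_1$ meet every class of $\cR(E_1)$. They are the configurations for $D_1$ with an extra i.i.d.\ variable at each port of type $j$. Merging this variable with the label of the link at that port, we see that the restriction of $\cR(E_1)$ to these configurations is isomorphic to $\cR(D_1)$.

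Thus $\cR(E_1)$ is ergodic and nonamenable. It is of type III$_1$ by Proposition \ref{prop.absorb}, so that $\cR(E_1) \cong \cR(D_1)$ by \ref{F3}. Define $E_2$ symmetrically. Applying Proposition \ref{prop.absorb} twice, we get
$$\cR(D_1) \cong \cR(E_1) \cong \cR(E_1 \sqcup E_2) \cong \cR(E_2) \cong \cR(D_2) \; . \qedhere$$
\end{proof}

\section{Gaussian actions of groups acting on trees}\label{sec.gaussian}

In this section, we prove Theorem \ref{thm.main} and Corollary \ref{cor.main}. Fix a locally finite tree $T$ with vertex set $V$, a vertex $o$, a nonelementary discrete subgroup $\Gamma < \Aut(T)$ and $0 < t < 2\sqrt{2\delta(\Gamma)}$. Discreteness means that the vertex stabilizers are finite.

We start with a concrete description of $\alh^t$. Let $\iota : V \to H$ be the embedding with total range such that $\iota(o)=0$ and $\|\iota(v)-\iota(w)\|^2 = d(v,w)$. Then $\alpha_g(\xi) = \pi(g)\xi + c_g$ is determined by $\alpha_g(\iota(v)) = \iota(gv)$, and $\alh^t_g(x) = \widehat{\pi}(g)x + t c_g$. For $x \in \Hh$, define the \emph{height function}
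$$h_x(v) = t \, \langle x,\iota(v)\rangle - \tfrac12 t^2 \, \|\iota(v)\|^2 \; .$$
Expanding the right hand side shows that $h_{g \cdot x}(gv) - h_x(v)$ does not depend on $v$. The increments of $\iota$ along the edges form an orthonormal basis of $H$. So $\alh^t$ is the natural action of $\Gamma$ on the space $X$ of functions $h : V \to \R$ modulo constants, where the increments of $h$ along the edges, oriented away from $o$, are independent with law $N(-t^2/2,t^2)$. We denote its orbit relation by $\cR$.

In a gluing datum, the links carry independent labels. The space $X$ has no such spare randomness at first sight. We extract it from the local maxima of $h$.

\begin{lemma}\label{lem.peaks}
The action $\Gamma \actson X$ is essentially free, and $\cR$ is isomorphic to each of its Bernoulli extensions.
\end{lemma}

\begin{proof}
Call $v$ a \emph{peak} of $h$ if the excess $u_v = h(v) - \max_{w \sim v} h(w)$ is strictly positive. Two peaks are never adjacent. Define $h^\flat$ by changing the value of $h$ at every peak so that its excess becomes $1$. The map $h \mapsto h^\flat$ is $\Gamma$-equivariant and does not change the sign of any increment. Let $X^\flat$ be the resulting factor of $X$.

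We check that $\Gamma \actson X^\flat$ is essentially free. An element $g \neq e$ moves infinitely many vertices, since otherwise infinitely many distinct conjugates of $g$ would fix $o$. So there are infinitely many disjoint pairs $\{\se,g\se\}$ of distinct unoriented edges. After orienting each $\se$, the events that the increments along $\se$ and $g\se$ have the same sign are independent, with probabilities bounded away from $1$. Hence $g \cdot h^\flat \neq h^\flat$ almost surely.

Given the signs of all increments, the increments are still independent. Apart from these signs, $h^\flat$ records the increments along the edges that contain no peak and, for every peak $v$, the numbers $d_{v,w} = \max_{w' \sim v} h(w') - h(w)$, $w \sim v$. Distinct peaks have no edge in common. So, given $h^\flat$, the excesses $u_v$ are independent. A vertex $v \neq o$ has one edge towards $o$ and $\deg(v)-1$ edges away from $o$. Therefore, the density of $u_v$ is proportional to
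\begin{equation}\label{eq.excess}
\exp\Bigl( -\frac{1}{2t^2} \sum_{w \sim v} (u + d_{v,w})^2 + \frac{\deg(v)-2}{2} \, u \Bigr) \; , \quad u > 0 \; .
\end{equation}
If $o$ is a peak, its density has an additional factor $e^u$. Removing this single factor does not change the measure class on $X$, and the laws \eqref{eq.excess} depend equivariantly on $(h^\flat,v)$. By Remark \ref{rem.decoration}, $\cR$ is a nontrivial Bernoulli extension of the orbit relation of $\Gamma \actson X^\flat$. We conclude by \eqref{eq.known} and point 3 of Lemma \ref{lem.bernoulli}.
\end{proof}

\begin{lemma}\label{lem.model}
There is a regular gluing datum $D$, over a relation with finite classes, such that $\cR \cong \cR(D)$.
\end{lemma}

\begin{proof}
Give the midpoint of every edge the average height of its endpoints, plus an independent $N(0,t^2/4)$ variable. The increments along the half edges are then independent with law $N(-t^2/4,t^2/2)$. This is the Gaussian action of the subdivided tree, with parameter $t/\sqrt2$. By Remark \ref{rem.decoration} and Lemma \ref{lem.peaks}, it generates a relation isomorphic to $\cR$. So we may assume that $\Gamma$ acts without inversions.

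Choose representatives $V_0 \ni o$ for the $\Gamma$-orbits in $V$. Independently, decorate every unoriented edge with a uniform variable in $[0,1]$, and every vertex $v$ with a uniform element $g_v$ of the finite set $\{g \in \Gamma \mid g^{-1}v \in V_0\}$. Let $\widetilde X$ be the resulting $\Gamma$-space. Its orbit relation $\widetilde\cR$ is again isomorphic to $\cR$.

Let $Y$ be the set of oriented edges with source in $V_0$, with the counting measure $\eta$. Let $\cS$ be the relation of having the same source. Let $J$ be the set of $\Gamma$-orbits of oriented edges, with the involution given by reversal, and consider the finite sets $A_j = Y \cap j$. Put
$$m_j = \eta|_{A_j} \otimes \unif(A_{\jb}) \otimes \Bigl(\text{law of } \frac{|A_{\jb}|}{|A_j|} \, e^u \Bigr) \quad\text{where $u$ has law } N(-t^2/2,t^2) \; .$$
Multiplying $N(-t^2/2,t^2)$ by the density $e^u$ gives $N(t^2/2,t^2)$. It follows that $\overline{m_j} = m_{\jb}$. By Lemma \ref{lem.regular}, $D = (m_j)_{j \in J}$ is a regular gluing datum.

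A point of $\widetilde X$ defines a configuration for $D$ as follows. The sites are the oriented edges of $T$, and a block consists of the edges with a given source. An edge $\se \in j$ from $v$ to $w$ has position $y(\se) = g_v^{-1}\se \in A_j$. It is linked to the reversed edge $\overline{\se}$, with ratio $e^{h(w)-h(v)} \, |A_{\jb}|/|A_j|$. The \emph{transition} $g_v^{-1}g_w$ belongs to the finite set of elements of $\Gamma$ that map $y(\overline{\se})$ to the reverse of $y(\se)$. If $\se$ points away from $o$, then given all $g_{v'}$ on the side of $v$, the position $y(\overline{\se})$ is uniform on $A_{\jb}$ and, given this position, the transition is uniform. For $\se \in j \in J^+$, we encode the transition and the uniform variable of the edge, bijectively, as one uniform label.

Fix $\se_0 \in Y$ with source $o$ and use it as the root. We have defined a map from $\{g_o = e\} \subset \widetilde X$ to the set of configurations whose root has position $\se_0$, which matches the normalized measures. It is invertible, since the positions and transitions allow us to reconstruct all $g_v$ successively. The sites with position $\se_0$ are the edges $g_v \se_0$ with $v \in \Gamma o$. Moving the root to $g_v\se_0$ amounts to applying $g_v^{-1}$, and these are exactly the elements of $\Gamma$ that send the given point into $\{g_o = e\}$. So $\widetilde\cR$ and $\cR(D)$ have isomorphic restrictions to sets that meet every class. They are isomorphic by \ref{F3}.
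\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemma \ref{lem.model}, both orbit relations are given by regular gluing data over relations with finite classes. They are ergodic and nonamenable by \eqref{eq.known}, because the actions are essentially free. So Theorem \ref{thm.unique} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Let $\F_2$ act on its Cayley tree. For small $t>0$, the action $\alh^t$ is strongly ergodic by \cite[Theorem A]{AIM19}. Its crossed product is full, because this holds for every free strongly ergodic nonsingular action of a biexact group \cite{HI16}. For free actions, both strong ergodicity and the inclusion $L^\infty(X) \subset L^\infty(X) \rtimes \Gamma$ only depend on the orbit relation. The corollary thus follows from Theorem \ref{thm.main}.
\end{proof}

\section{Nonsingular Bernoulli actions of free products}

It remains to prove Theorem \ref{thm.bernoulli}. Consider an action \eqref{eq.bernoulli} such that $\sigma$ is nonatomic and $\rd\nu/\rd\nu'$ is not essentially one-to-one. Denote by $\cR$ its orbit relation. By \cite[Proposition 7.1]{VW17}, every action \eqref{eq.bernoulli} with $\nu \neq \nu'$ is essentially free, ergodic and of type III.

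We place the coordinate $x_g$ on the edge from $ga^{-1}$ to $g$. It has law $\nu$ if this edge points away from $e$, and law $\nu'$ otherwise. We call $\log (\rd\nu/\rd\nu')(x_g)$ the \emph{mark} of the edge. Then
\begin{equation}\label{eq.marks}
-\log \om(g^{-1} \cdot x,x) = \text{the signed sum of the marks of the edges crossed from $e$ to $g$.}
\end{equation}

\begin{lemma}\label{lem.model2}
Let $\cS$ be the orbit relation of $\Lambda \actson (Y,\eta) = [0,1]^\Lambda$. Let $D$ consist of $m$ and $\overline{m}$, where $m = \eta \otimes \eta \otimes (\text{law of } e^{-s})$ and $s$ has law $\sigma$. Then $\cR \cong \cR(D)$.
\end{lemma}

\begin{proof}
Since $\int e^{-s} \, \rd\sigma(s) = 1$, this is a gluing datum. Keeping only the marks gives another action of the form \eqref{eq.bernoulli}, with base space $\R$. Its orbit relation $\cQ$ is ergodic of type III. The measures $\nu$ and $\nu'$ have the same conditional laws given the mark, so that $\cR$ is a nontrivial Bernoulli extension of $\cQ$.

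In a configuration for $D$, the sites are indexed by $\Gamma$, the blocks are the cosets $g\Lambda$ and the links join $g$ to $ga$. So $\cR(D)$ is the Bernoulli extension of $\cQ$ with fibers $[0,1]^2$. We conclude by point 2 of Lemma \ref{lem.bernoulli}.
\end{proof}

We use the following consequence of \cite[Theorem C and Lemma 3.1]{VV22}. Assume that $\Lambda$ is nonamenable and biexact and that $\sigma$ is nonatomic. Let $\vphi$ be the state on $M = L^\infty(X) \rtimes \Gamma$ given by $\mu$. If $\psi$ is a faithful normal state on $M$ with nonamenable centralizer, there exist a nonzero $v \in M$ and $\gamma > 0$ such that
\begin{equation}\label{eq.solid}
\gamma^{\mathrm{i}s} \, [\mathrm{D}\vphi : \mathrm{D}\psi]_s \, \sigma_s^\psi(v) = v \quad\text{for all $s \in \R$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.bernoulli}]
Denote by $\cR_i$ the two orbit relations, on $(X_i,\mu_i)$. We first prove that the conditions are sufficient. In point 2, this follows at once from Lemma \ref{lem.model2}.

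In point 1, take an ergodic relation $\cS$ of type II$_\infty$ on $(Y,\eta)$, with $\eta$ invariant, and subsets $Y_i \subset Y$ of finite measure such that $\cS|_{Y_i}$ is isomorphic to the orbit relation of $\beta_i$. After multiplication by $\eta(Y_i)$, the datum of Lemma \ref{lem.model2} becomes a datum $D_i$ over $\cS$ whose ports lie in $Y_i$. It is regular by Lemma \ref{lem.regular}. The restriction of $\cR(D_i)$ to the configurations rooted in $Y_i$ is isomorphic to $\cR_i$. So $\cR(D_i)$ is ergodic and, by \ref{F3}, isomorphic to $\cR_i$. Case (a) of Proposition \ref{prop.absorb} gives $\cR(D_1) \cong \cR(D_1 \sqcup D_2) \cong \cR(D_2)$.

Conversely, let $\Theta : X_1 \to X_2$ be an orbit equivalence. Denote by $\om_i$ the Radon--Nikodym cocycles and by $\cT_i \subset \cR_i$ the orbit relation of $\Lambda_i$. The action $\Lambda_i \actson (X_i,\mu_i)$ is a pmp Bernoulli action with nonatomic base, and is thus conjugate to $\beta_i$. Since the marks are independent and nonatomic, \eqref{eq.marks} shows that $\cT_i$ is the kernel of $\om_i$.

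Use $\Theta$ to identify the two spaces and the two crossed products. We apply \eqref{eq.solid} to the state $\vphi$ given by $\mu_2$ and the state $\psi$ given by $\mu_1$, whose centralizer contains $L(\Lambda_1)$. We have
$$[\mathrm{D}\vphi : \mathrm{D}\psi]_s = \Bigl(\frac{\rd\mu_2}{\rd\mu_1}\Bigr)^{\mathrm{i}s} \quad\text{and}\quad \sigma_s^\psi(u_g) = \Bigl(\frac{\rd\mu_1}{\rd(g_*\mu_1)}\Bigr)^{\mathrm{i}s} \, u_g \quad\text{for $g \in \Z * \Lambda_1$.}$$
If $v_g$ is a nonzero Fourier coefficient of $v$, it follows that $g_*\mu_1 = \gamma \mu_2$ on the support of $v_g$. Replacing $\Theta$ by $\Theta \circ g$, we may thus assume that $\Theta$ scales the measure by a constant on a nonnull set $B \subset X_1$. Then $\Theta$ carries $\om_1$ to $\om_2$ on $\cR_1|_B$. In particular, it carries $\cT_1|_B$ onto $\cT_2|_{\Theta(B)}$. So $\beta_1$ and $\beta_2$ are stably orbit equivalent, and point 1 is proven.

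Finally, assume that $\sigma_1,\sigma_2$ are concentrated on an independent Borel set $K$. Since $\cT_1$ and $\cT_2$ are ergodic, $\Theta|_B$ induces a bijection between their classes. Let $s_i(x)$ be the mark of the edge from $e$ to $a$, which has law $\sigma_i$. Almost surely, all marks are distinct elements of $K$. A signed sum of distinct elements of $K$ lies in $K$ only if it consists of a single term, with a plus sign. So by \eqref{eq.marks}, the function $s_i$ maps the $\cT_i$-class of $x$ bijectively onto
$$K \cap \{ -\log\om_i(x',x) \mid x' \in [x]_{\cR_i} \} \; .$$
This set does not change if we restrict $x'$ to a given nonnull subset of $X_i$. It is therefore the same for corresponding classes of $\cT_1$ and $\cT_2$.

Define $\Psi : X_1 \to X_2$ by sending $x$ to the unique point in the corresponding $\cT_2$-class that satisfies $s_2(\Psi(x)) = s_1(x)$. Then $\Psi$ is a bijection. It is piecewise a composition of $\Theta$ with elements of $\Lambda_1$ and $\Lambda_2$, and is thus a nonsingular isomorphism of $\cT_1$ onto $\cT_2$. By ergodicity, $\Psi_*\mu_1 = \mu_2$. So $\beta_1$ and $\beta_2$ are orbit equivalent, and $\sigma_1 = \sigma_2$.
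\end{proof}

\begin{remark}
Every probability measure $\sigma$ on $\R$ with $\int e^{-s} \, \rd\sigma(s) = 1$ arises from a pair $\nu \sim \nu'$ on $Z = \R \times [0,1]$. Take a nonatomic probability measure on a compact independent set that charges both sides of $0$. Its measure class contains a continuum of such $\sigma$. By point 2 of Theorem \ref{thm.bernoulli}, the corresponding actions of $\F_3 = \Z * \F_2$ are pairwise not orbit equivalent.
\end{remark}

\end{document}
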